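\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\oo}{\mathcal O}
\newcommand{\pu}{\mathbb P^1}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newenvironment{stm}[2]{\par\medskip\noindent\textbf{#1 #2.} --- \itshape\ignorespaces}{\par\medskip}
\newenvironment{rmk}[2]{\par\medskip\noindent\textsc{#1 #2.} --- \ignorespaces}{\par\medskip}
\newenvironment{pf}[1][Proof]{\par\noindent\textit{#1} --- \ignorespaces}{\hfill$\Box$\par\medskip}

\begin{document}

\begin{center}
{\large\bf COVERINGS AND SPECIAL DIVISORS\\[2pt] ON AN ARBITRARY CURVE}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
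\end{center}

\bigskip
\centerline{\Large\bf Introduction}
\bigskip

We study the varieties $W^r_d(C)$ of special line bundles on a complex curve $C$ of genus $g$ which is not assumed to be general in any sense. We show that, in codimension up to a constant times $\sqrt g$, every failure of the Brill--Noether and Gieseker--Petri theorems is accounted for by a single covering $C\to X$. When $C$ covers no irrational curve, this determines $\dim W^r_d(C)$ exactly in that range. The order $\sqrt g$ is the best possible.

\medskip

The question is suggested by the paper of d'Almeida, Gruson and Perrin \cite{AGP}. On a curve of genus 5, neither hyperelliptic nor trigonal, $W^1_4$ is a double cover of a plane quintic. A line in this quintic corresponds to a double covering of an elliptic curve \cite{ACGH}, and they prove that a conic corresponds to an \'etale double covering of a curve of genus 3. The reducibility of $W^1_{g-1}$ in every genus was studied by Teixidor \cite{Te}. Coverings also appear in the theorems of Martens, Mumford, Keem and Coppens on curves for which $\dim W^r_d$ is close to $d-2r$ (see \cite[IV.5]{ACGH}, \cite{Ke}, \cite{Co}). These results rest on the geometry of pencils.

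For arbitrary $r$ there is a complete theory for the \emph{general} covering $\pi:C\to\pu$ of degree $k$. Put $\rho(g,r,d)=g-(r+1)(g-d+r)$ and, for $g-d+r\geq1$,
$$\rho_k(g,r,d)=\max\{\rho(g,r-\ell,d)-\ell k\ :\ 0\leq\ell\leq\min(r,g-d+r-1)\}.$$
Pflueger \cite{Pf} and Jensen--Ranganathan \cite{JR} proved that $\dim W^r_d=\rho_k(g,r,d)$ for such a covering. More precisely, for a bundle $\oo(\vec e)=\bigoplus_{i=1}^k\oo(e_i)$ on $\pu$, put $u(\vec e)=h^1(\mathcal End\,\oo(\vec e))$, and let $W^{\vec e}$ be the locus of line bundles $L$ such that $\pi_*L$ is $\oo(\vec e)$ or a specialization of it. By H.~Larson \cite{La}, Cook-Powell--Jensen \cite{CPJ} and Larson--Larson--Vogt \cite{LLV}, $W^{\vec e}$ has codimension $u(\vec e)$ and is irreducible if $u(\vec e)<g$. Descriptions valid for every covering are classical for $k=2,3$. General curves on Hirzebruch surfaces are treated in \cite{LV}, and \cite{Vo} is a recent survey.

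\medskip

In the first section we differentiate an element of the kernel of the Petri map along a family of line bundles. In the second we apply this to a given covering. A covering of degree $k\geq2$ is \emph{primitive} if it is not a composite of two coverings of degree at least 2. This holds for instance if $k$ is prime, and for every simply branched covering of $\pu$.

\begin{stm}{Theorem}{0.1}
Let $\pi:C\to\pu$ be any primitive covering of degree $k$ and genus $g$. If $g>(k-1)(6u(\vec e)+7)$, then $W^{\vec e}$ is irreducible, normal and Cohen--Macaulay of dimension $g-u(\vec e)$, and its general point $L$ satisfies $\pi_*L\simeq\oo(\vec e)$.
\end{stm}

In the third section no covering is given, and we construct one. Write $\mu_L:H^0(L)\otimes H^0(K\otimes L^{-1})\to H^0(K)$ for the Petri map, and $\Bun_k(X)$ for the stack of vector bundles of rank $k$ on $X$. The following is the main result.

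\begin{stm}{Theorem}{0.2}
Let $C$ be any curve of genus $g\geq2$ and let $c\geq1$ be an integer. At least one of the following holds.

{\rm(i)} For every $d$, the map $\mu_L$ is injective outside a closed subset of $\Pic^d(C)$ of codimension greater than $c$.

{\rm(ii)} There is a morphism $\pi:C\to X$ of degree $k<90c$ onto a curve of genus $\gamma$, with $k^2\gamma\leq40500\,c^2$, such that for every $d$ the morphism
$$\pi_*:\Pic^d(C)\longrightarrow\Bun_k(X)$$
is smooth outside a closed subset of codimension greater than $c$.

If $c\leq\sqrt g/202$, then $k\geq2$ in case {\rm(ii)}.
\end{stm}

Thus in case (ii), away from codimension greater than $c$, each $W^r_d(C)$ is smooth over the Brill--Noether locus of rank $k$ on $X$, and $k$ and the genus of $X$ are bounded independently of $g$. Combining the two sections, we obtain the formula of Pflueger and Jensen--Ranganathan with no generality assumption.

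\begin{stm}{Theorem}{0.3}
Let $C$ be a curve of genus $g\geq2$ and gonality $k$ which has no morphism of degree at least $2$ onto a curve of positive genus (for example, a curve with simple Jacobian). Let $r\geq0$ and $g-d+r\geq1$. Then
$$\dim W^r_d(C)=\rho_k(g,r,d)$$
as soon as one of the two sides is at least $\displaystyle g-\max\Big(\frac{\sqrt g}{202},\ \frac{g-k}{6k}\Big)$.
\end{stm}

The constants are not optimal, and the theorems say nothing new in genus 5. The orders of magnitude $g/k$ in Theorem 0.1 and $\sqrt g$ in Theorems 0.2 and 0.3 cannot be improved (Remarks 2.6 and 3.8).

\section{Relations and their derivatives}

\subsection{Notation and reminders}

The curves $C$ and $X$ are smooth, projective and connected over $\mathbb C$. The curve $C$ has genus $g\geq2$ and canonical bundle $K$, and we put $L^*=K\otimes L^{-1}$. If $L$ is a general point of an irreducible subvariety $W\subset\Pic^d(C)$, the image of $\mu_L$ is orthogonal to $T_LW$ \cite[IV.4]{ACGH}.

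A line bundle has \emph{level} $i$ if its degree is $g-1+i$. For $i\geq0$, the special line bundles of level $i$ form a subset of codimension at least $i+1$. A general line bundle of level $i\geq0$ therefore has $h^0=i$, and it has no base point if $i\geq2$.

We write $(x,y)$ for a point of $C\times C$, $p_1,p_2$ for the projections and $\Delta$ for the diagonal. A divisor has \emph{bidegree} $(n,n)$ if it has degree $n$ on the fibres of both projections. If $\Sigma$ is effective of bidegree $(n,n)$ and $M,N$ have levels $i,j$, adjunction gives
\begin{equation}\label{chi}
\chi(\Sigma,M\boxtimes N)=n(i+j)-\tfrac12\Sigma^2 .
\end{equation}

\begin{stm}{Fact}{1.1}
A symmetric divisor $\Sigma$ of bidegree $(n,n)$ satisfies $\Sigma\cdot(\Sigma-\Delta)\leq2n(n-1)$.
\end{stm}

\begin{pf}
Let $\alpha$ be the endomorphism of $H^1(C,\mathbb Z)$ induced by $\Sigma$. Then $\Sigma\cdot\Delta=2n-\tr\alpha$ and $\Sigma^2=2n^2-\tr\alpha^2$. The eigenvalues of $\alpha$ are real, because $\alpha$ is fixed by the Rosati involution. The product of the nonzero ones is an integer, so their quadratic mean $q$ is at least 1. If there are $m$ of them, $\tr\alpha\leq mq\leq mq^2=\tr\alpha^2$.
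\end{pf}

\subsection{The construction}

Let $Z$ be either $C\times C$, or the reduced curve $C\times_XC$ attached to a covering $C\to X$. A \emph{relation on $Z$} for a pair $(M,N)$ of line bundles is a section of $(M\boxtimes N)|_Z$ which vanishes on $\Delta$. On $C\times C$, the relations form the kernel of $H^0(M)\otimes H^0(N)\to H^0(M\otimes N)$.

Let $W\subset\Pic^d(C)$ be irreducible of codimension $c$, and suppose that $(L,L^*)$ has a nonzero relation on $Z$ for general $L\in W$. By generic base change we can choose such a relation $F_L$ depending regularly on $L$ in a smooth dense open subset of $W$. Fix a general $L\in W$ and a general effective divisor $P$ of degree $c$, and put $F=F_L$. We identify finite subsets of $C$ with reduced divisors, and $z$ denotes a chosen local coordinate at the point under consideration.

\begin{stm}{Lemma}{1.2}
To each finite subset $I\subset C\setminus P$ one can attach a relation $F_I$ on $Z$ for the pair $\big(L(|I|P+I),\,L^*(|I|P+I)\big)$, with $F_\emptyset=F$ and the following properties.

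{\rm(i)} If all the $F_L$ vanish on a component of $Z$, so do all the $F_I$.

{\rm(ii)} Let $(x_0,y_0)\in Z$, with $x_0\neq y_0$ outside $P$. Regard $F_I$ as a rational section of $L\boxtimes L^*$. Multiply it by $z(x)$ if $x_0\in I$, and by $-z(y)$ if $y_0\in I$. The result is regular at $(x_0,y_0)$, with value $F_{I\setminus\{x_0,y_0\}}(x_0,y_0)$.

{\rm(iii)} If $q\in I$, then $z(x)z(y)F_I$ vanishes at $(q,q)$.
\end{stm}

\begin{pf}
We use the deformations familiar from the KP hierarchy (see \cite{SW}). Let $\Lambda=\mathbb C[t_q:q\in I]/(t_q^2:q\in I)$, and let $t_p$, for $p\in P$, be elements of its maximal ideal. Put $t_p=0$ for $p\notin P\cup I$. Let $L_t$ be the deformation of $L$ over $\Lambda$ whose sections near $p$ are the rational sections $\sigma$ of $L\otimes\Lambda$ such that $\exp(-t_p/z)\sigma$ is regular at $p$. Note that $(L_t)^*=(L^*)_{-t}$.

The derivative of this construction with respect to $t_p$ is, up to sign, the class in $H^1(\oo_C)$ of the principal part $1/z$ at $p$. As $p$ varies these classes span $H^1(\oo_C)$. Since $P$ is general, those with $p\in P$ form a basis of a complement of $T_LW$. By the formal implicit function theorem, there is a unique choice of $(t_p)_{p\in P}$ for which $L_t$ is a $\Lambda$-point of $W$.

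The value of our relation at this $\Lambda$-point is $\sum_{J\subset I}F_J\prod_{q\in J}t_q$, where the $F_J$ are rational sections of $L\boxtimes L^*$ on $Z$. By uniqueness, $F_J$ does not depend on the set $I\supset J$. The $F_J$ vanish on $\Delta$ and satisfy (i). Near any point $(x_0,y_0)$ of $Z$ we have
$$\sum_JF_J\prod_{q\in J}t_q=\exp\Big(\frac{t_{x_0}}{z(x)}-\frac{t_{y_0}}{z(y)}\Big)\,G$$
with $G$ regular. Expanding the exponential, and using $t_q^2=0$ for $q\in I$, gives the bound on the poles as well as (ii) and (iii).
\end{pf}

\section{The case of a given covering}

In this section $\pi:C\to X$ has degree $k$ and $X$ has genus $\gamma$. Put $\Sigma=C\times_XC$. This is a reduced divisor, the inverse image of the diagonal of $X\times X$. A union $T$ of components of $\Sigma$ has bidegree $(w,w)$ for some $w=w(T)$, and $T\cdot\Sigma=(2-2\gamma)kw$. We put
\begin{equation}\label{phi}
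\varphi(T)=T\cdot\Sigma-\tfrac12T^2=(1-\gamma)kw+\tfrac12\,T\cdot(\Sigma-T).
\end{equation}

\subsection{The differential of the direct image}

\begin{stm}{Fact}{2.1}
The morphism $\pi_*:\Pic^d(C)\to\Bun_k(X)$ is smooth at $L$ if and only if $(L,L^*)$ has no nonzero relation on $\Sigma$.
\end{stm}

\begin{pf}
Source and target are smooth, and the differential is the natural map $H^1(\pi_*\oo_C)\to H^1(\mathcal End\,\pi_*L)$. We have $(\pi_*L)^\vee\otimes K_X=\pi_*(L^*)$, so its Serre dual is the multiplication $H^0(\pi_*L\otimes\pi_*(L^*))\to H^0(K)$. This is the restriction map from $H^0(\Sigma,L\boxtimes L^*)$ to $\Delta$.
\end{pf}

\begin{stm}{Proposition}{2.2}
Suppose that $\pi_*$ fails to be smooth along a subvariety $W\subset\Pic^d(C)$ of codimension $c$. Then there is a nonempty union $T$ of components of $\Sigma-\Delta$ such that
$$\varphi(T)\leq(6c+k+2)\,w(T).$$
\end{stm}

\begin{pf}
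Take $W$ irreducible and apply Lemma 1.2 with $Z=\Sigma$. Let $T$ be the union of the components on which $F_L$ is not identically zero for general $L\in W$. The $F_I$ are then sections, with the poles allowed by the lemma, of the line bundle
$$\cL=(L\boxtimes L^*)(T-\Sigma)|_T .$$
By (\ref{chi}), $\chi(\cL)=-\varphi(T)$.

Let $Q$ be a general fibre of $\pi$. It is reduced and disjoint from $P$, and $F$ vanishes at no point of $T\cap(Q\times Q)$. Fix $q_0\in Q$ and consider on $T$ the Cartier divisor
$$G=p_1^*(3P+q_0)+p_2^*(3P+q_0)+p_1^*Q .$$
It has degree $(6c+k+2)w$. It suffices to show that $H^1(\cL(G))=0$, that is, that every section $\eta$ of $\omega_T\otimes\cL^{-1}(-G)$ is zero.

At the points of $Q$ we use a coordinate $z$ pulled back from $X$. For $u\neq q_0$ near $q_0$ and $q\in Q$, let $u_q$ be the point near $q$ with $\pi(u_q)=\pi(u)$. Let $I=\{q\}$ or $I=\{q_0,q\}$, where $q\in Q\setminus\{q_0\}$. Since $(q,q)\notin T$, we have $p_1^*q+p_2^*q\leq p_1^*Q$ on $T$. Hence $F_{I\cup\{u\}}\eta$ is a section of $\omega_T$ whose only poles are simple ones, at the smooth points of $T$ having $u$ as a coordinate. The residue theorem and Lemma 1.2(ii) give
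\begin{equation}\label{res}
\sum_{q'\in Q\setminus\{q_0\}}\Big(\frac{F_I\eta}{dz}(u,u_{q'})-\frac{F_I\eta}{dz}(u_{q'},u)\Big)=0,
\end{equation}
where the points not lying on $T$ are omitted. This is an identity of Laurent series in $z=z(u)$.

Suppose that $\eta\neq0$. Every component of $T$ contains a point $(q_0,q)$, so the least order of vanishing $m$ of $\eta$ at the points $(q_0,q)$ and $(q,q_0)$ of $T$ is finite. Let $\alpha_q$ and $\beta_q$ be the coefficients of $z^m$ in $F\eta/dz$ at $(q_0,q)$ and $(q,q_0)$, taken to be zero for a point not on $T$. They are not all zero.

We use Lemma 1.2(ii) again. At these two points $F_{\{q\}}$ has leading terms $-F/z$ and $F/z$, and it is regular at the other points occurring in (\ref{res}). The coefficient of $z^{m-1}$ in (\ref{res}) gives $\alpha_q+\beta_q=0$. The section $F_{\{q_0,q\}}$ has leading term $-F/z^2$ at both points, and at most simple poles at the others. The coefficient of $z^{m-2}$ gives $\alpha_q-\beta_q=0$. So all $\alpha_q$ and $\beta_q$ vanish, a contradiction.
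\end{pf}

\subsection{Primitive coverings}

Let $R=2g-2-k(2\gamma-2)$ be the degree of the ramification divisor. We have $R=(\Sigma-\Delta)\cdot\Delta$.

\begin{stm}{Lemma}{2.3}
If $\pi$ is primitive, every nonempty union $T$ of components of $\Sigma-\Delta$ satisfies $T\cdot(\Sigma-T)\geq R$.
\end{stm}

\begin{pf}
Let $\widetilde C\to X$ be the Galois closure, with group $H$. Let $f_1,\dots,f_k:\widetilde C\to C$ be the morphisms over $X$, and $\Gamma_a\subset C\times\widetilde C$ the graph of $f_a$. The group $H$ permutes the $f_a$ primitively. Let $T_a$ be the set of indices $b$ such that $(f_a,f_b)$ maps $\widetilde C$ into $T$.

The morphism $1\times f_b:C\times\widetilde C\to C\times C$ has degree $|H|/k$. It pulls $\Sigma$ back to $\sum_a\Gamma_a$, and $T$ back to the sum of the $\Gamma_a$ with $b\in T_a$. Summing over $b$, we get
$$|H|\ T\cdot(\Sigma-T)=\sum_{a\neq a'}|T_a\setminus T_{a'}|\ \Gamma_a\cdot\Gamma_{a'} .$$
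The sets $T_a$ are nonempty and have the same cardinality. The equivalence relation $T_a=T_{a'}$ is $H$-invariant, and it has more than one class because $a\notin T_a$. By primitivity it is equality. So all the coefficients $|T_a\setminus T_{a'}|$ are at least 1. For $T=\Sigma-\Delta$ they all equal 1. Since $\Gamma_a\cdot\Gamma_{a'}\geq0$, the lemma follows.
\end{pf}

Since $w(T)\leq k-1$, Proposition 2.2, Lemma 2.3 and (\ref{phi}) give the following.

\begin{stm}{Corollary}{2.4}
Let $\pi$ be primitive. If $\pi_*$ fails to be smooth along a subvariety of codimension $c$, then $R\leq2(k-1)(6c+k\gamma+2)$. For $X=\pu$ this reads $g\leq(k-1)(6c+1)$.
\end{stm}

\subsection{Link with splitting loci}

We use the following published results.

\begin{stm}{Fact}{2.5}
{\rm(i)} The closure of the point $\oo(\vec e)$ in $\Bun_k(\pu)$ has codimension $u(\vec e)$. It is normal and Cohen--Macaulay {\rm\cite[Corollary 1.3]{LLV}}.

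{\rm(ii)} For a general covering of $\pu$ of degree $k$ and genus $g>u(\vec e)$, the locus $W^{\vec e}$ is irreducible of dimension $g-u(\vec e)$ {\rm(\cite[Theorem 1.2]{La}, \cite[Theorem 1.2]{LLV})}.

{\rm(iii)} For a general curve of genus $g$ and gonality $k$, we have $\dim W^r_d=\rho_k(g,r,d)$ when this number is nonnegative {\rm(\cite{Pf}, \cite{JR})}.
\end{stm}

The number $g-\rho_k(g,r,d)$ depends only on $k$, $r$ and $g-d$. Comparing (ii) and (iii) in large genus, we see that
\begin{equation}\label{umin}
u(\vec e)\geq g-\rho_k(g,r,d)\quad\text{if}\quad\chi(\oo(\vec e))=d-g+1\ \text{ and }\ h^0(\oo(\vec e))\geq r+1 .
\end{equation}

\begin{pf}[Proof of Theorem 0.1]
The scheme $W^{\vec e}$ is the inverse image under $\pi_*$ of the closed substack of Fact 2.5(i). Its components therefore have codimension at most $u=u(\vec e)$. By Corollary 2.4, $\pi_*$ is smooth outside a subset of codimension at least $u+2$. Hence $W^{\vec e}$ has pure codimension $u$, is regular in codimension one, and has splitting type exactly $\vec e$ at its generic points. It is Cohen--Macaulay because it has the expected codimension, and so it is normal.

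It remains to see that $W^{\vec e}$ is nonempty and connected. The deformations of $\pi$ are unobstructed and the general one is simply branched. So $\pi$ is a member of a family, over a smooth connected curve, whose general member satisfies Fact 2.5(ii). The relative locus $W^{\vec e}$ is proper over the base, and its components have dimension at least $g-u+1$. None of them lies in our fibre, which has dimension at most $g-u$. That fibre is thus a limit of nonempty connected fibres, and Zariski's connectedness theorem applies.
\end{pf}

\section{The general study}

From now on, relations are relations on $C\times C$. We pass from special line bundles to general ones, then from general line bundles to a correspondence, and finally to a covering.

\subsection{Preliminaries}

Let $L,L'$ have level 0, let $E=x_1+\dots+x_i$ and $E'=y_1+\dots+y_j$ be general, and put $(M,N)=(L(E),L'(E'))$. We consider two kinds of \emph{general pairs of levels $(i,j)$}:
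\begin{itemize}
\item \emph{free} pairs, where $(L,L')$ is general; equivalently, $M$ and $N$ are general and independent;
\item \emph{linked} pairs, where $L$ is general and $L'=L^*$; equivalently, $M$ is general and $N=M^*(D)$ for a general effective divisor $D$ of degree $i+j$.
\end{itemize}
Exchanging $M$ and $N$, or adding a general point to one of them, gives a general pair of the same kind. Let $\sigma_x$ and $\tau_y$ span $H^0(L(x))$ and $H^0(L'(y))$. They have simple poles at $x$ and $y$, and the $\sigma_{x_a}\otimes\tau_{y_b}$ form a basis of $H^0(M)\otimes H^0(N)$.

\begin{stm}{Proposition}{3.1}
If the Petri map fails to be injective at the general point of an irreducible subvariety $W\subset\Pic^d(C)$ of codimension $c$, then the general linked pair of levels $(15c,15c)$ has a nonzero relation.
\end{stm}

\begin{pf}
Apply Lemma 1.2 to a general point $L_1\in W$, with $Z=C\times C$. Put $a=h^0(L_1)$ and $b=h^0(L_1^*)$; both are at least 2. The Petri map kills no nonzero decomposable tensor, so its rank is at least $a+b-1$. Hence $a+b-1\leq c$. In particular $c\geq3$ and $|a-b|\leq c-3$.

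We can therefore choose $\varepsilon_p\in\{-1,1,2\}$, for $p\in P$, with sum $b-a$. The line bundle $L=L_1(\sum\varepsilon_pp)$ has level 0. It is general, because the map $W\times C^c\to\Pic^{g-1}(C)$ which defines it has surjective differential at a general point. We take $L'=L^*$.

Fix a general $q\in C$, and put $V=H^0(L_1(3P+q))$ and $V'=H^0(L_1^*(3P+q))$. These two line bundles contain $L$ and $L^*$, so they are nonspecial and $\dim V+\dim V'=6c+2$. For general $x,y$, the relations $F_{\{x,y\}}$ and $F_{\{x,y,q\}}$ lie in
$$(V\oplus\mathbb C\sigma_x\oplus\mathbb C\sigma_y)\otimes(V'\oplus\mathbb C\tau_x\oplus\mathbb C\tau_y).$$
By Lemma 1.2(iii) they involve neither $\sigma_x\otimes\tau_x$ nor $\sigma_y\otimes\tau_y$. By Lemma 1.2(ii), the determinant of their coefficients on $\sigma_x\otimes\tau_y$ and $\sigma_y\otimes\tau_x$ is a nonzero multiple of
$$F(x,y)F_{\{q\}}(y,x)-F(y,x)F_{\{q\}}(x,y).$$
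This is not identically zero, since its residue at $x=q$ is $-2F(q,y)F(y,q)$. Consequently, in the space of rational differentials,
$$\sigma_x\tau_y\in VV'+\sigma_xV'+\sigma_yV'+V\tau_x+V\tau_y .$$
Take $E,E'$ general of degree $15c$. The $225c^2$ products $\sigma_x\tau_y$, with $x\in E$ and $y\in E'$, lie in a space of dimension at most $(3c+1)^2+30c(6c+2)$. For $c\geq3$ this is less than $225c^2$.
\end{pf}

\subsection{Construction of a correspondence}

In this subsection we fix one of the two kinds of pairs, and \emph{we assume that the general pair of levels $(\nu,\nu)$ has a nonzero relation}. We look for a range in which the rank of multiplication grows linearly. As in Gotzmann's persistence theorem \cite{Go}, such growth forces a base locus.

Let $m(i,j)=m(j,i)$ be the rank of $H^0(M)\otimes H^0(N)\to H^0(M\otimes N)$ for a general pair of levels $(i,j)$. For general $y$ put
$$S(M,N,y)=\{\sigma\in H^0(M)\ :\ \sigma\tau_y\in H^0(M)\cdot H^0(N)\}.$$
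This is the space of restrictions to $C\times\{y\}$ of the relations of $(M,N(y))$. Its codimension is $n(i,j)=m(i,j+1)-m(i,j)$. Its elements vanish at $y$, so $n(i,j)\geq1$ for $i\geq1$.

For $i,j\geq\nu$ there is a nonzero relation. Permuting the points of $E$ and of $E'$, we see that
\begin{equation}\label{corner}
\text{for } i,j\geq\nu,\text{ each }\sigma_{x_a}\otimes\tau_{y_b}\text{ has a nonzero coefficient in some relation.}
\end{equation}

\begin{stm}{Lemma}{3.2}
There are integers $1\leq n<\nu\leq l$ with the following properties.

{\rm(i)} We have $n(i,j)=n$ for $l\leq i,j\leq l+2$. The integer $\delta=m(l,l)-2nl$ satisfies $\delta+n^2\leq5\nu^2$.

{\rm(ii)} In this range of levels, $S(M,N,y)$ depends only on the general point $(M,y)$. Writing it $S(M,y)$, we have $S(M,y)=S(M(x),y)\cap H^0(M)$ for general $x$, when $M$ has level $l$ or $l+1$.
\end{stm}

\begin{pf}
For general $x$ and $y'$ there are inclusions
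\begin{equation}\label{incl}
S(M,N,y)\subset S(M,N(y'),y),\qquad S(M,N,y)\subset S(M(x),N,y)\cap H^0(M).
\end{equation}
The first gives $n(i,j+1)\leq n(i,j)$. Let $i,j\geq\nu$. By (\ref{corner}), $S(M(x),N,y)$ is not contained in $H^0(M)$, so it meets $H^0(M)$ in codimension $n(i+1,j)$. The second inclusion then gives $n(i+1,j)\leq n(i,j)$. Again by (\ref{corner}), $n(\nu,\nu)\leq n(\nu,\nu-1)\leq\nu-1$.

The $\nu$ numbers $n(i,i)$, for $i=\nu,\nu+2,\dots,3\nu-2$, are thus nonincreasing and lie between 1 and $\nu-1$. Two consecutive ones are equal, say $n(l,l)=n(l+2,l+2)=n$. Then $m(l,l)\leq\nu^2+2(\nu-1)(l-\nu)\leq5\nu^2$, and (i) follows.

In the range of (i) the inclusions (\ref{incl}) are equalities. Write $N=N_0(D)$ with $D$ general and effective, where $N_0=\oo_C$ for free pairs and $N_0=M^*$ for linked pairs. By the first equality, $S$ is unchanged if we add a general point to $D$ and then remove another point. Replacing the points of $D$ one at a time, we see that $S$ does not depend on $D$. The second equality completes (ii).
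\end{pf}

Such a compatible family of subspaces is always defined by a divisor. The argument is modelled on the local symbols of Rosenlicht and Serre \cite[III]{Se}.

\begin{stm}{Lemma}{3.3}
Let $l\geq n\geq1$. For general $M$ of level $l$, $l+1$ or $l+2$, let $S(M)\subset H^0(M)$ be a subspace of codimension $n$, depending algebraically on the isomorphism class of $M$. Suppose that $S(M)=S(M(x))\cap H^0(M)$ for general $(M,x)$ with $M$ of level $l$ or $l+1$. Then there is an effective divisor $D$ of degree $n$ such that $S(M)=H^0(M(-D))$ for general $M$ of each of the three levels.
\end{stm}

\begin{pf}
A finite family $a=(a_p)$ of principal parts of $M^*$ defines a linear form $\langle a,\sigma\rangle=\sum_p\Res_p(a_p\sigma)$ on the rational sections of $M$ which are regular on its support. For $M$ general of level $l$ or $l+1$, let $A(M)$ be the space of those $a$ which annihilate $S(M(x))$ for general $x$.

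\smallskip
1. \emph{The map $A(M)\to S(M)^\perp$ is an isomorphism.} Let $\lambda\in S(M)^\perp$, and represent it by some $a$. Since $H^0(M)/S(M)=H^0(M(x))/S(M(x))$, the form $\lambda$ has a unique extension $\lambda_x\in S(M(x))^\perp$. The form $\lambda_x-\langle a,\cdot\rangle$ vanishes on $H^0(M)$. It is therefore $\sigma\mapsto\Res_x(\xi(x)\sigma)$ for a unique $\xi(x)$ in the fibre of $M^*$ at $x$. This defines a rational section $\xi$ of $M^*$; let $[\xi]$ be the family of its principal parts. The residue theorem gives $\lambda_x=\langle a-[\xi],\cdot\rangle$ for general $x$, which proves surjectivity.

If $a\in A(M)$ vanishes on $H^0(M)$, then $a=[\xi]$ for some rational section $\xi$, by Serre duality. Moreover $a$ vanishes on $H^0(M)+S(M(x))=H^0(M(x))$. The residue theorem gives $\xi(x)=0$ for general $x$, so $a=0$.

The construction can be made over the function field of the Picard variety, so $A(M)$ depends algebraically on $M$.

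\smallskip
2. \emph{For general $(M,x)$ with $M$ of level $l$, we have $A(M(x))=A(M)$.} Here $x$ is outside the support of $A(M)$, and we identify $M$ with $M(x)$ away from $x$. Let $a\in A(M)$ correspond to $\lambda$. For general $x'$, the extension of $\lambda$ to $S(M(x+x'))^\perp$ restricts to $\lambda_x$ and to $\lambda_{x'}$. It therefore agrees with $a$ on $H^0(M(x))+H^0(M(x'))=H^0(M(x+x'))$. So $A(M)\subset A(M(x))$, and both have dimension $n$.

\smallskip
3. \emph{The space $A(M)$ is a module.} There is a finite set $B\subset C$ such that, for each $x\notin B$, step 2 holds for general $M$. Let $f$ be a rational function whose divisor avoids $B$. Adding and removing points alternately, we find for general $M$ of level $l$ that $A(M(\operatorname{div}f))=A(M)$, with support disjoint from $\operatorname{div}f$. On the other hand, multiplication by $f$ is an isomorphism $M(\operatorname{div}f)\to M$, so $A(M(\operatorname{div}f))=fA(M)$. Hence $fA(M)=A(M)$.

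Choose an affine open subset of $C$ containing $B$, and finitely many generators of its ring which do not vanish on $B$. Applying the above to them, we see that $A(M)$ is supported on this open subset and is a module over its ring. Thus $A(M)=M^*(D)/M^*$ for an effective divisor $D=D(M)$ of degree $n$. By step 2, $D(M)=D(M(x-x'))$ for general $x,x'$, so $D$ is constant. Finally, $S(M)$, $S(M(x))$ and $S(M(x+x'))$ are the annihilators of $A(M)$.
\end{pf}

For general $y$ we obtain an effective divisor $D_y$ of degree $n$ with
$$S(M,y)=H^0(M(-D_y)).$$
If $M$ is general of level $l+1$, then $M(-D_y)$ is general of level at least 2, so $D_y$ is the base divisor of $S(M,y)$. Hence $D_y$ depends algebraically on $y$, and $D_y\geq y$.

\begin{stm}{Proposition}{3.4}
There is a symmetric effective divisor $\Sigma\geq\Delta$ on $C\times C$, of bidegree $(n,n)$, which cuts out $D_y$ on $C\times\{y\}$ for general $y$. Moreover:

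{\rm(i)} in the linked case, the relations of a general pair of levels $(l+1,l+1)$ vanish on $\Sigma-\Delta$;

{\rm(ii)} in the free case, $\Sigma$ contains no fibre of $p_1$ or $p_2$, and the relations of a general pair of levels $(l+1,l+1)$ or $(l+1,l+2)$ vanish on $\Sigma$.
\end{stm}

\begin{pf}
Let $\Sigma_1$ be the effective divisor, containing no fibre of $p_2$, which cuts out the $D_y$. Let $F$ be a relation of a general pair $(M,N)$ of the stated levels, and let $y$ be general.

In the free case, $(M,N(-y),y)$ is a general triple. So $F(\cdot,y)\in S(M,y)$, and $F$ vanishes on $\Sigma_1$. In the linked case, $(M(y),N(-y),y)$ is a general triple of levels $(l+2,l)$, and $F$ is also a relation of $(M(y),N)$. So $F(\cdot,y)\in H^0(M(y-D_y))$, and $F$ vanishes on $\Sigma_1-\Delta$.

Let $\Sigma$ be the supremum of $\Sigma_1$ and its transpose. Exchanging $M$ and $N$, we see in both cases that the relations of levels $(l+1,l+1)$ vanish on $\Sigma-\Delta$. Write $N=N_1(y)$ with $(M,N_1,y)$ general. The restrictions of these relations to $C\times\{y\}$ then fill $S(M,y)$, whose base divisor is $D_y$. So $\Sigma-\Delta$ cuts out at most $D_y$. Since $\Delta$ has the same multiplicity in $\Sigma$ and in $\Sigma_1$, the divisor $\Sigma$ cuts out exactly $D_y$.

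In the free case the relations of levels $(l+1,l+1)$ vanish on $\Sigma$. If $\Sigma$ contained $\{p\}\times C$, the general pairs $(M,N)$ and $(M(-p),N)$ would have the same relations. But the dimensions of their spaces of relations differ by $l+1-n>0$. By symmetry $\Sigma$ contains no fibre at all, and $\Sigma=\Sigma_1$.
\end{pf}

\begin{stm}{Lemma}{3.5}
In the free case, $-\frac12\Sigma^2\leq\delta$. In the linked case the same holds if $\Delta$ has multiplicity $1$ in $\Sigma$, and for any multiplicity we have
$$-\tfrac12\Sigma^2\leq\delta+h^0(\cB),\qquad\text{where }\ \cB=\oo(-\Sigma)|_\Delta .$$
\end{stm}

\begin{pf}
Take a general pair $(M,N)=(L(E),L'(E'))$ of levels $(i,i)$ with $i$ very large. Let $U\subset H^0(M)\otimes H^0(N)$ be the span of the relations of the pairs $(L(E_1),L'(E_1'))$, where $E_1\leq E$ and $E_1'\leq E'$ have degree $l+1$.

We count modulo $U$. The $\sigma_{x_a}\otimes\tau_{y_b}$ with $a,b\leq l$ span a space of dimension at most $m(l,l)$. For each $b>l$, those with $a\leq l$ add at most $n$ to the dimension, and likewise for each $a>l$ those with $b\leq l$. By (\ref{corner}), those with $a,b>l$ add nothing. Thus
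$$\operatorname{codim}U\leq m(l,l)+2n(i-l)=2ni+\delta .$$
By Kodaira vanishing, $H^0(M)\otimes H^0(N)$ maps onto $H^0(\Sigma,M\boxtimes N)$, which has dimension at least $2ni-\frac12\Sigma^2$ by (\ref{chi}). If $\overline U$ is the image of $U$, we get $-\frac12\Sigma^2\leq\delta+\dim\overline U$.

In the first two situations of the statement, $\overline U=0$ by Proposition 3.4. In the linked case, $\overline U$ lies in the kernel of the restriction to $\Sigma-\Delta$. Since $M\otimes N=K(E+E')$ and $\oo(\Delta)|_\Delta=K^{-1}$, this kernel is $H^0(\cB(E+E'))$.

Let $F$ be a relation of $(M_1,N_1)=(L(E_1),L^*(E_1'))$. Its image is the section of $\cB(E_1+E_1')$ obtained by dividing $F$ by an equation of $\Sigma-\Delta$ and restricting to $\Delta$. For $y\in E_1+E_1'$, the triple $(M_1,N_1(-y),y)$ is general, because $N_1=M_1^*(E_1+E_1')$. So $F(\cdot,y)$ vanishes on $D_y$, whereas $\Sigma-\Delta$ cuts out only $D_y-y$. The image of $F$ therefore vanishes at each such $y$, and $\overline U\subset H^0(\cB)$.
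\end{pf}

\subsection{The linked case}

\begin{stm}{Proposition}{3.6}
If the general linked pair of levels $(\nu,\nu)$ has a nonzero relation, so does the general free pair of levels $(6\nu,6\nu)$.
\end{stm}

\begin{pf}
Put $\kappa=5\nu^2$, so that $\delta+n^2\leq\kappa$. We first find an effective divisor $\Sigma_0\geq\Delta$ of bidegree $(n_0,n_0)$ with
$$n_0\leq n\qquad\text{and}\qquad-\tfrac12\Sigma_0^2\leq4\kappa .$$
If $\Delta$ has multiplicity 1 in $\Sigma$, take $\Sigma_0=\Sigma$. Suppose that $\Sigma\geq2\Delta$. Since $\chi(\cB)=1-g-\Sigma\cdot\Delta$, Lemma 3.5 can be written in the two ways
\begin{equation}\label{two}
-\tfrac12\Sigma^2\leq\delta+h^0(\cB),\qquad-\tfrac12(\Sigma-\Delta)^2\leq\delta+h^1(\cB).
\end{equation}
The left sides add up to $g-1-\Sigma\cdot(\Sigma-\Delta)$. By Fact 1.1,
$$g+1-h^0(\cB)-h^1(\cB)\leq2\delta+2n(n-1)+2\leq2\kappa .$$
Choose $\cB'\in\{\cB,\cB^*\}$ of degree $d'\leq g-1$, and put $r'=h^0(\cB')-1$. By Riemann--Roch the last inequality says that $d'\leq2r'+2\kappa$. If $r'\leq2\kappa+1$, then by (\ref{two}) we can take for $\Sigma_0$ one of $\Sigma$ and $\Sigma-\Delta$.

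Otherwise $d'\leq3r'-2$, and we use a classical argument (cf. \cite[Lemme 5.1]{Be}). By Castelnuovo's bound, a nondegenerate curve of degree at most $3r'-2$ in $\mathbb P^{r'}$ has genus less than its degree. So the map defined by $|\cB'|$ is not birational onto its image. Its degree is then 2, since $d'<3r'$. The image has degree at most $r'+\kappa<2r'$. By Clifford's theorem the hyperplane bundle on its normalization $C'$ is nonspecial, so $C'$ has genus $\gamma'\leq\kappa$. We take $\Sigma_0=C\times_{C'}C$, for which $n_0=2\leq n$ and $-\frac12\Sigma_0^2=4(\gamma'-1)$.

Now let $(M,N)$ be a general free pair of levels $(6\nu,6\nu)$. By (\ref{chi}),
$$\chi\big((M\boxtimes N)(-\Sigma_0)\big)=36\nu^2-12n_0\nu+\tfrac12\Sigma_0^2>0 .$$
The $H^2$ of this line bundle is dual to $H^0((M^*\boxtimes N^*)(\Sigma_0))$. The latter is zero, because the restriction to a general $C\times\{y\}$ is a general line bundle of negative level. So $M\boxtimes N$ has a nonzero section vanishing on $\Sigma_0\geq\Delta$.
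\end{pf}

\subsection{The free case}

\begin{stm}{Proposition}{3.7}
Suppose that the general free pair of levels $(\nu,\nu)$ has a nonzero relation. Then $\Sigma=C\times_XC$ for a morphism $\pi:C\to X$ of degree $k<\nu$ onto a curve of genus $\gamma$, with $k^2\gamma\leq5\nu^2$. Every nonempty union $T$ of components of $\Sigma-\Delta$ satisfies $\varphi(T)>2\nu\,w(T)$.
\end{stm}

\begin{pf}
As $\Sigma$ contains no fibre, $D_y$ is defined for every $y\in C$. Let $M$ be general of level $l+1$. The line bundles $M(-D_y)$ form a family with one parameter and have level at least 2, so none of them is special. The trivial bundle $H^0(M)\otimes\oo_C$ therefore maps onto the rank $n$ bundle $\cE=p_{2*}(p_1^*M|_\Sigma)$, which maps onto $M$. Let
$$\cS\subset\cK\subset H^0(M)\otimes\oo_C$$
be the kernels of the maps to $\cE$ and to $M$. Their fibres at $y$ are $H^0(M(-D_y))$ and $H^0(M(-y))$.

\smallskip
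1. \emph{Slopes.} Let $N$ be general of level $l+1$ and let $y$ be general. By Proposition 3.4(ii),
$$H^0(\cS\otimes N)=H^0(\cK\otimes N),\qquad H^0(\cS\otimes N(y))=H^0(\cK\otimes N(y)).$$
These are the spaces of relations of $(M,N)$ and $(M,N(y))$. Their dimensions differ by $l+1-n$, which is the rank of $\cS$. So $h^1(\cS\otimes N)=h^1(\cS\otimes N(y))$. By duality every section of $\cS^\vee\otimes N^*$ vanishes at the general point $y$, and hence both $H^1$ are zero. It follows that
\begin{equation}\label{van}
H^0\big((\cK/\cS)\otimes N\big)=H^0\big((\cK/\cS)\otimes N(y)\big)=0 .
\end{equation}
By Riemann--Roch, every quotient bundle of $\cS$ has slope at least $-(l+1)$, and every subbundle of $\cK/\cS$ has slope at most $-(l+2)$.

\smallskip
2. \emph{We have $D_x=D_y$ for $(x,y)\in\Sigma$.} Let $\Gamma$ be the normalization of a component of $\Sigma$, and let $d_1,d_2$ be the degrees of $p_1,p_2:\Gamma\to C$. Since $\Sigma$ is symmetric, we may assume that $d_1\geq d_2$. On $\Gamma$ we have $x\leq D_y$, so $p_2^*\cS\subset p_1^*\cK$.

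In characteristic zero, pull-back preserves semistability. So the Harder--Narasimhan slopes of $p_2^*\cS$ are at least $-(l+1)d_2$. Those of $p_1^*(\cK/\cS)$ are at most $-(l+2)d_1$, which is smaller. Hence $p_2^*\cS\subset p_1^*\cS$, and these two subbundles of the same rank are equal. Taking base divisors gives $D_x=D_y$ at a general point of $\Gamma$, and so everywhere on $\Gamma$.

\smallskip
3. \emph{The covering.} Let $X$ be the normalization of the image of $y\mapsto D_y$ in the symmetric product of $C$, and let $\pi:C\to X$ be the induced morphism, of degree $k$. Let $s$ be the multiplicity of $\Delta$ in $\Sigma$. For general $y$, step 2 shows that $D_y$ is supported on the fibre of $\pi$ through $y$. Each point $y'$ of this fibre has multiplicity $s$ in $D_{y'}=D_y$. Thus $\Sigma=s\,(C\times_XC)$ and $n=sk$.

We have $H^0(\Sigma,M\boxtimes N)=H^0(\cE\otimes N)$, and the kernel of $\cE\to M$ is $\cK/\cS$. By (\ref{van}), no nonzero section of $(M\boxtimes N)|_\Sigma$ vanishes on $\Delta$. Let $0<T\leq\Sigma-\Delta$ have bidegree $(w,w)$. Then $(M\boxtimes N)(T-\Sigma)|_T$ has no nonzero section, so its Euler characteristic is at most zero. By (\ref{chi}),
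\begin{equation}\label{big}
T\cdot\Sigma-\tfrac12T^2\geq2(l+1)w .
\end{equation}
If $s\geq2$ we may take $T=C\times_XC$. The left side is then $(2s-1)k^2(1-\gamma)<2nk$, which contradicts $n<l$. So $s=1$ and $k=n$. Now (\ref{big}) gives the last assertion, and Lemma 3.5 gives $k^2\gamma=n^2-\frac12\Sigma^2\leq n^2+\delta\leq5\nu^2$.
\end{pf}

\subsection{The main theorems}

\begin{pf}[Proof of Theorem 0.2]
Suppose that (i) fails. A relation remains a relation when the levels are increased. So by Proposition 3.1 the general linked pair of levels $(15c,15c)$ has a nonzero relation. By Proposition 3.6, so does the general free pair of levels $(90c,90c)$.

Proposition 3.7 gives $\pi:C\to X$ with $k<90c$ and $k^2\gamma\leq40500\,c^2$. For every nonempty union $T$ of components of $C\times_XC-\Delta$, it also gives
$$\varphi(T)>180c\,w(T)\geq(6c+k+2)\,w(T).$$
By Proposition 2.2, the locus where $\pi_*$ is not smooth has codimension greater than $c$, in every degree. Finally, $k=1$ implies $g\leq40500\,c^2<(202c)^2$.
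\end{pf}

\begin{pf}[Proof of Theorem 0.3]
By Fact 2.5(iii) and semicontinuity, $\dim W^r_d(C)\geq\rho_k(g,r,d)$ when the right side is nonnegative. It remains to show that a component $W$ of $W^r_d(C)$ of codimension $c\leq\max\big(\sqrt g/202,(g-k)/(6k)\big)$ satisfies $c\geq g-\rho_k(g,r,d)$. Note that $c\geq1$. Let $L$ be a general point of $W$.

If $\mu_L$ is injective, then $c\geq(r+1)(g-d+r)\geq g-\rho_k(g,r,d)$. Suppose that it is not. We claim that there is a covering $\pi:C\to\pu$ such that $\pi_*$ is smooth at $L$. If $c\leq\sqrt g/202$, we take the covering of Theorem 0.2(ii); it has degree at least 2, so $X=\pu$ by hypothesis. If $c\leq(g-k)/(6k)$, we take a covering of degree $k$. It is primitive, by the minimality of $k$ and the hypothesis on $C$, and Corollary 2.4 applies.

Let $k'\geq k$ be the degree of $\pi$, and write $\pi_*L=\oo(\vec e)$. Smoothness and (\ref{umin}) give
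$$c\geq u(\vec e)\geq g-\rho_{k'}(g,r,d)\geq g-\rho_k(g,r,d),$$
as required.
\end{pf}

We end with the two examples which show that the ranges have the right order.

\begin{rmk}{Remark}{2.6 \textup{(complement to Theorem 0.1)}}
Let $k$ be prime and let $C$ be the curve $y^k=f(x)$, with $f$ squarefree of degree $km$. The covering $\pi=x$ is primitive. For any $L$, multiplication by $y$ is a map $\pi_*L\to\pi_*L\otimes\oo(m)$ with irreducible characteristic polynomial. So $\pi_*L$ is never $\oo^{k-1}\oplus\oo(m+1)$, since the last summand would be invariant (cf. \cite{LV}). This splitting type has $u=(k-1)m=2(g+k-1)/k$. The conclusion of Theorem 0.1 thus fails for a value of $u$ of order $g/k$.
\end{rmk}

\begin{rmk}{Remark}{3.8}
A very general smooth plane curve of degree $k+1\geq6$ has simple Jacobian, gonality $k$ and genus $g=k(k-1)/2$, and its $W^1_k$ is a curve. For $d=g-k+2$ we have $\dim W^1_d\geq d-k+1$, whereas $\rho_k(g,1,d)=d-k$. So the formula of Theorem 0.3 fails in codimension at most $2k-3<\sqrt{8g}$. By the proof above, for $c=2k-3$ this curve satisfies neither (i) of Theorem 0.2, nor (ii) with a covering of degree at least 2.
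\end{rmk}

\end{document}
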